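\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title[The steady laminar plume]{Existence and self-similar asymptotics of the steady plume above a point source of heat at Prandtl number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a steady solution of the Boussinesq equations in $\R^3$ with uniform gravity, driven by a point source of heat in a fluid at rest at infinity. The Prandtl number is one and the power of the source is arbitrary. We prove that far above the source the velocity and the temperature converge to the self-similar plume of Zeldovich and Yih. The proof is not perturbative. It rests on a Morawetz-type inequality for one-signed axisymmetric vorticity and on a sharp Gagliardo--Nirenberg inequality.
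\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Formulation of the problem}
We consider the steady flow set up by a point source of heat in an unbounded fluid. It is governed by the Boussinesq system
\begin{equation}\label{B}
\begin{cases}
u\cdot\nabla u+\nabla p=\nu\Delta u+\theta e,\\
\dv(u\theta)=\kappa\Delta\theta+Q\delta_0,\\
\dv u=0,
\end{cases}\qquad x=(x_1,x_2,z)\in\R^3 .
\end{equation}
Here $e=(0,0,1)$, $\theta$ is the excess temperature measured in units of buoyancy, and $Q>0$ is the power of the source. The fluid is unheated and at rest at infinity:
\begin{equation}\label{rest}
\lim_{|x|\to\infty}\theta(x)=0,\qquad \lim_{R\to\infty}R^{-3}\int_{|x|<R}|u|^2\,dx=0 .
\end{equation}
The second condition is imposed in the mean because the heated column is not expected to slow down as it rises.

Let $r=(x_1^2+x_2^2)^{1/2}$ and $u=v(r,z)e_r+w(r,z)e$. Boundary layer theory replaces \eqref{B}, for large $z$, by
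\begin{equation}\label{BL}
\begin{cases}
vw_r+ww_z=\nu r^{-1}(rw_r)_r+\theta,\qquad (rv)_r+(rw)_z=0,\\
v\theta_r+w\theta_z=\kappa r^{-1}(r\theta_r)_r,\qquad 2\pi\int_0^\infty w\theta\,r\,dr=Q .
\end{cases}
\end{equation}
When the Prandtl number $\nu/\kappa$ equals one, \eqref{BL} has the explicit solution
\begin{equation}\label{Yih}
w_Y=W\Big(1+\frac{Wr^2}{12\nu z}\Big)^{-2},\quad
\theta_Y=\frac{Q}{3\pi\nu z}\Big(1+\frac{Wr^2}{12\nu z}\Big)^{-3},\quad
W=\sqrt{\frac{Q}{2\pi\nu}} .
\end{equation}
We set $\theta_Y=0$ for $z\le0$. The questions are whether \eqref{B}--\eqref{rest} has a solution, and whether \eqref{Yih} describes it.

The problem has no small parameter. Indeed, if $(u,p,\theta)$ solves \eqref{B} with
\begin{equation}\label{norm}
\nu=\kappa=1,\qquad Q=2\pi,
\end{equation}
then $(Wu,W^2p,W^3\theta/\nu)(Wx/\nu)$ solves it for any given $\nu=\kappa$ and $Q$.

\subsection{Review of the literature}
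Zeldovich \cite{Z} predicted in 1937 that a round laminar plume has width of order $z^{1/2}$, constant velocity, and temperature of order $z^{-1}$. The profile \eqref{Yih} is due to Yih \cite{Y}; see also Fujii \cite{F}. Baum \cite{Ba} matched the plume formally to an outer flow, and Kurdyumov and Li\~n\'an \cite{KL} solved \eqref{B} numerically. These works do not prove that a solution exists.

The existence theory for steady Boussinesq flows in $\R^3$ assumes that gravity decays at infinity. Acevedo, Cortez and Jarr\'in \cite{ACJ} construct solutions in $\dot H^1$ when $e$ is replaced by a field in $L^{3/2}\cap\dot H^{1/2}$; see also \cite{J}. They single out the constant field in the whole space as a question left open. With uniform gravity the energy method fails, since a nonzero heat flux crosses every horizontal plane above the source and the work $\int w\theta\,dx$ diverges. To our knowledge, no steady solution was known for a localized source of nonzero total power, at any Prandtl number.

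For flows along a plate, steady boundary layer expansions have been justified globally downstream by Iyer \cite{I} and by Iyer and Masmoudi \cite{IM}. There the viscosity is small and the inflow is prescribed close to an approximate solution. Neither device is available for \eqref{B}. Table \ref{tab} summarizes the situation.

\begin{table}[h]
\caption{Steady Boussinesq flows in $\R^3$}\label{tab}
\begin{tabular}{|c|c|c|}
\hline
Gravity & Equations & Result\\ \hline
decaying & full system & existence \cite{ACJ,J}\\ \hline
uniform & boundary layer & similarity solutions \cite{Z,Y,F}\\ \hline
uniform & full system & formal or numerical \cite{Ba,KL}\\ \hline
uniform & full system, $\nu=\kappa$ & existence and asymptotics (this paper)\\ \hline
\end{tabular}
\end{table}

\subsection{Main result and comments}
\begin{theorem}\label{main}
Let $\nu=\kappa>0$ and $Q>0$. Then \eqref{B}--\eqref{rest} has an axisymmetric distributional solution without swirl. It is smooth away from the origin, $u$ is continuous on $\R^3$, and $\theta>0$. Moreover:

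{\rm(i)} For large $R$,
\[
\int_{|x|<R}|u|^2\,dx\le CR^2,\qquad \int_{|x|<R}\theta\,dx\le CR,\qquad \max_{|x|=R}\theta\le C\frac{\log R}{R},
\]
and $u$ tends to zero along every ray from the origin except the upward vertical one.

{\rm(ii)} For every $K>0$,
\[
\lim_{z\to+\infty}\ \sup_{r^2\le Kz}\big(|u-w_Ye|+z|\theta-\theta_Y|\big)=0 .
\]

{\rm(iii)} $\displaystyle\lim_{R\to\infty}R^{-1}\int_{|x|<R}|\theta-\theta_Y|\,dx=0$.
\end{theorem}

In particular Zeldovich's laws hold, with Yih's constants.

\begin{corollary}\label{cor}
As $z\to+\infty$, this solution satisfies
\[
u(0,0,z)\to\sqrt{\frac{Q}{2\pi\nu}}\,e,\qquad z\,\theta(0,0,z)\to\frac{Q}{3\pi\nu}.
\]
Its Dirichlet integral is infinite, and $u\notin L^q(\R^3)$ for every $q<\infty$.
\end{corollary}

We comment on the proof and on the scope of the result.

(1) Hmidi and Rousset \cite{HR} observed that for $\nu=\kappa=1$ the quantity $\omega/r-\theta/2$, where $\omega=v_z-w_r$, satisfies an equation without a buoyancy term. A source on the axis does not force that equation. We can therefore look for a solution with $\omega=r\theta/2$, whose vorticity is then positive.

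(2) The main a priori estimate comes from testing the heat equation with $(z-a)/|x-ae|$, in the spirit of Morawetz \cite{M}. The resulting quadratic form in the vorticity has a positive kernel. Symmetrization of the Biot--Savart kernel is a familiar tool for moments of the vorticity; see \cite{CJ}.

(3) We do not assume that the plume is slender. We prove it by adding two inequalities for the axial velocity, one of which is a localized form of an identity of Egamberganov and Yao \cite{EY}. We then pass to the boundary layer limit using the von Mises variable. The limit is identified by the sharp inequality of Del Pino and Dolbeault \cite{DD}, for which $w_Y^{3/4}$ is an optimizer.

(4) The reduction in (1) uses both $\nu=\kappa$ and the position of the source on the axis. Other Prandtl numbers and general sources are not treated. We claim neither uniqueness nor a rate in (ii).

\medskip
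\noindent{\bf Notation.} From now on we assume \eqref{norm}. We put
\[
s=\frac{r^2}2,\qquad dm=ds\,dz=\frac{dx}{2\pi},\qquad \rho_a=|x-ae|,\qquad g_a=\frac{z-a}{\rho_a}.
\]
We write $B_R(a)=\{\rho_a<R\}$, $B_R=B_R(0)$, and $w_0(a)=w|_{r=0,\,z=a}$. The notation $A\lesssim B$ means $A\le CB$.

\section{Reduction to a scalar equation}\label{s2}
\subsection{The Biot--Savart law}
Let $\Om\ge0$ be axisymmetric, with $\Om\in L^2_{loc}(\R^3)$ and $\int r^2\Om(1+|x|)^{-3}dx<\infty$. As in \cite{Ni}, we also regard functions of $(r,z)$ as functions of $X=(X',z)\in\R^4\times\R$ with $|X'|=r$. For such functions $dX=\pi r^2dx$. Define $u[\Om]=ve_r+we$ by
\begin{equation}\label{BS}
\begin{gathered}
\phi(X)=\frac1{8\pi^2}\int_{\R^5}\frac{\Om(Y)\,dY}{|X-Y|^3},\qquad \psi=r^2\phi\ge0,\\
v=-\frac{\psi_z}r=-r\phi_z,\qquad w=\frac{\psi_r}r=2\phi+r\phi_r .
\end{gathered}
\end{equation}
Since $-\Delta_X\phi=\Om$, we have $\dv u=0$ and $v_z-w_r=r\Om$. Equivalently, $\curl u=\Om\xi$ with $\xi=(-x_2,x_1,0)$. If $\Om$ has compact support, $u[\Om]$ is the usual Biot--Savart velocity and $\int|u|^2dx=\int\Om\psi\,dx$.

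On the axis, using $\p_ag_a=-r^2\rho_a^{-3}$, we get
\begin{equation}\label{axis}
w_0(a)=\frac1{4\pi}\int\frac{r^2\Om}{\rho_a^3}\,dx,\qquad \int_a^cw_0=\frac1{4\pi}\int\Om\,(g_a-g_c)\,dx .
\end{equation}
Hence
\begin{equation}\label{mass}
\int_{B_R(a)}\Om\,dx\lesssim\int_{a-3R/2}^{a+3R/2}w_0 .
\end{equation}
The kernel of $u[\Om]$ in \eqref{BS} is $O(|X-Y|^{-3}+r|X-Y|^{-4})$, so
\begin{equation}\label{far}
\sup_{B_R(a)}|u[\Om]|\lesssim w_0(a)\qquad\text{if }\Om=0\text{ in }B_{2R}(a).
\end{equation}

By axial symmetry, $\curl(u\cdot\nabla u)=\dv(u\Om)\,\xi$. Also $\Delta(\Om\xi)=\xi\Delta\Om-\curl(2\Om e)$. Therefore
\begin{equation}\label{curl}
\curl(u\cdot\nabla u-\Delta u-2\Om e)=\big(\dv(u\Om)-\Delta\Om\big)\,\xi
\end{equation}
in distributions. Since $\xi\delta_0=0$, we take $\theta=2\Om$ and study the single equation
\begin{equation}\label{S}
\dv(u\Om)-\Delta\Om=\pi\delta_0,\qquad u=u[\Om].
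\end{equation}

\subsection{A Morawetz-type inequality}
\begin{lemma}\label{Mor}
Let $\Om\ge0$ be axisymmetric, bounded and compactly supported. Put $u=u[\Om]$ and $M(a)=\int\Om\psi\rho_a^{-3}dx$. Then
\begin{gather}
\int\Om\,u\cdot\nabla g_a\,dx\ge\frac12M(a),\label{M1}\\
w_0(a)^2+\sup_{R>0}R^{-3}\int_{B_R(a)}|u|^2dx\lesssim M(a).\label{M2}
\end{gather}
\end{lemma}
\begin{proof}
We may take $a=0$. By \eqref{BS}, $u\cdot\nabla g_0=r^2|X|^{-3}(2\phi+X\cdot\nabla\phi)$. Since $2X\cdot(X-Y)=|X-Y|^2+|X|^2-|Y|^2$,
\[
(2+X\cdot\nabla_X)\frac1{|X-Y|^3}=\frac1{2|X-Y|^3}-\frac32\,\frac{|X|^2-|Y|^2}{|X-Y|^5}.
\]
The first term contributes $M(0)/2$ to the integral in \eqref{M1}. After symmetrization, the second contributes the absolutely convergent integral
\[
\frac{3}{32\pi^3}\iint\frac{(|Y|^{-3}-|X|^{-3})(|X|^2-|Y|^2)}{|X-Y|^5}\,\Om(X)\Om(Y)\,dX\,dY\ge0 .
\]
This proves \eqref{M1}.

If $|X|\le|Y|$, then $|X-Y|\le2|Y|$. Hence
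\[
M(0)\gtrsim\iint_{|X|\le|Y|}\frac{\Om(X)\Om(Y)}{|X|^3|Y|^3}\,dX\,dY\gtrsim w_0(0)^2 .
\]
Finally, split $\Om$ into its parts inside and outside $B_{2R}$. The velocity of the inner part has squared $L^2$ norm at most $\int_{B_{2R}}\Om\psi\,dx\le8R^3M(0)$. The outer part is controlled by \eqref{far}.
\end{proof}

\section{Construction of the solution}\label{s3}
In this section we prove the following theorem and then recover the pressure.

\begin{theorem}\label{exist}
Equation \eqref{S} has an axisymmetric solution $\Om>0$ which is smooth away from the origin. It satisfies $\Om\in W^{1,q}_{loc}$ for $q<3/2$ and $u\in W^{1,q}_{loc}$ for $q<3$. For all $t>0$, $a\in\R$ and $R\ge1$,
\begin{gather}
\int_{\{\Om<t\}}|\nabla\Om|^2dx\le\pi t,\qquad |\{\Om>t\}|\lesssim t^{-3},\label{E1}\\
w_0(a)\lesssim1,\qquad \int_{B_R(a)}\Om\,dx\lesssim R,\qquad \int_{B_R(a)}|u|^2dx\lesssim R^3,\label{E2}\\
\int_{-2R}^{-R}w_0^2\lesssim1,\qquad \int_{B_R}|u|^2dx\lesssim R^2,\label{E3}\\
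\Om(x)\lesssim|x|^{-1}\log|x|\quad\text{for }|x|\ge2 .\label{E4}
\end{gather}
\end{theorem}

\subsection{Estimates for the approximate solutions}
For $n\ge2$, let $f_n\in C_c^\infty(B_{1/n})$ be radial and nonnegative, with integral $\pi$. Consider
\begin{equation}\label{app}
u[\Om_n]\cdot\nabla\Om_n-\Delta\Om_n=f_n\ \text{ in }B_n,\qquad \Om_n=0\ \text{ on }\R^3\setminus B_n .
\end{equation}
For axisymmetric $0\le\bar\Om\in L^2(B_n)$, the drift $u[\bar\Om]\in L^6$ is divergence free and depends continuously on $\bar\Om$. The linear Dirichlet problem with this drift has a unique solution in $H_0^1(B_n)$. That solution is nonnegative, axisymmetric, and bounded in $H_0^1$ independently of $\bar\Om$. Schauder's theorem in $L^2(B_n)$ therefore gives a solution of \eqref{app}. By elliptic regularity it belongs to $W^{2,q}(B_n)$ for all $q<\infty$.

\begin{proposition}
The solutions of \eqref{app} satisfy \eqref{E1}--\eqref{E3} uniformly in $n$.
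\end{proposition}
\begin{proof}
We drop the index on $\Om_n$. Testing with $\min(\Om,t)$ and using Sobolev's inequality gives \eqref{E1}, as in \cite{BG}. Consequently
\begin{equation}\label{sets}
\int_E\Om\,dx\lesssim|E|^{2/3},\qquad \int_E\Om^2dx\lesssim|E|^{1/3}.
\end{equation}

{\bf Step 1. The basic inequality.}
The outward flux of $\Om$ through $\p B_n$ is a nonnegative measure of mass $\pi$. We have $g_a\le1$, $g_a\in W^{2,q}_{loc}$ for $q<3/2$, and $\Delta g_a=-2(z-a)\rho_a^{-3}$. Green's formula and \eqref{M1} give
\begin{equation}\label{basic}
\frac12M(a)\le\int f_n(1-g_a)\,dx+2\int\Om\,\frac{z-a}{\rho_a^3}\,dx .
\end{equation}
The first term on the right is at most $2\pi$, and it is $O(a^{-2})$ for $a\le-1$.

Fix $0\le\chi\in C_c^\infty(-1,1)$ with $\chi=1$ on $[-\frac12,\frac12]$. We integrate \eqref{basic} against $\chi((a-c)/L)\,da$. Since $(z-a)\rho_a^{-3}=\p_a\rho_a^{-1}$, integration by parts gives the first of the bounds
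\begin{equation}\label{ker}
\Big|\int\chi\Big(\frac{a-c}L\Big)\frac{z-a}{\rho_a^3}\,da\Big|\lesssim
\begin{cases}L^{-1}\log(2+L/r),&\rho_c\le2L,\\ L\rho_c^{-2},&\rho_c>2L.\end{cases}
\end{equation}
The second is immediate.

{\bf Step 2. Bounds along the whole axis.}
Take $L=1$. We have $\rho_c^{-2}\le r^2\rho_c^{-3}$ unless $r^2<\rho_c$. The set $\{r^2<\rho_c,\ R<\rho_c<2R\}$ has volume $O(R^2)$, so by \eqref{sets} it contributes $O(R^{-2/3})$ to $\int\Om\rho_c^{-2}dx$. The logarithm in \eqref{ker} is also controlled by \eqref{sets}. Thus
\[
\int_{|a-c|<1/2}M(a)\,da\lesssim1+w_0(c).
\]
By \eqref{axis} and \eqref{sets}, $w_0(c)\lesssim1+w_0(a)$ for $|a-c|<1/2$. Now \eqref{M2} gives $w_0(c)^2\lesssim1+w_0(c)$. Therefore
\begin{equation}\label{unit}
w_0(c)+\int_{|a-c|<1/2}M(a)\,da\lesssim1 .
\end{equation}
Together with \eqref{mass} and \eqref{M2}, this proves \eqref{E2}.

{\bf Step 3. Decay below the source.}
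Take $L\ge1$ and $c=-4L$. By \eqref{E2} and \eqref{sets},
\[
L\int_{\rho_c>2L}\Om\rho_c^{-2}dx+L^{-1}\int_{B_{2L}(c)}\Om\log_+(1/r)\,dx\lesssim1 .
\]
So \eqref{basic}, \eqref{ker} and \eqref{mass} yield
\begin{equation}\label{boot}
\int_{|a+4L|<L/2}M(a)\,da\lesssim1+\frac{\log 2L}{L}\int_{-7L}^{-L}w_0 .
\end{equation}
By \eqref{unit}, the right side is $O(\log2L)$. Cover $(-7L,-L)$ by a bounded number of intervals of the kinds in \eqref{boot} and \eqref{unit}. Then \eqref{M2} gives $\int_{-7L}^{-L}w_0\lesssim(L\log2L)^{1/2}$. So the right side of \eqref{boot} is in fact bounded, and
\[
\int_{-2R}^{-R}M(a)\,da\lesssim1\qquad(R\ge1).
\]
Choose $a\in(-2R,-R)$ with $M(a)\lesssim R^{-1}$. Since $B_R\subset B_{3R}(a)$, both parts of \eqref{E3} follow from \eqref{M2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
By \eqref{E1}, $\int_{\{t<\Om_n<2t\}}|\nabla\Om_n|^q\lesssim t^{2q-3}$. Thus $\Om_n$ is bounded in $W^{1,q}_{loc}$ for $q<3/2$, and a subsequence converges to some $\Om$ in $L^q_{loc}$ for all $q<3$. By \eqref{axis} and \eqref{E3},
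\[
\int_{|x|>R}r^2\Om_n|x|^{-3}dx\lesssim R^{-1/2}.
\]
With \eqref{far}, this shows that $u[\Om_n]\to u[\Om]$ in $W^{1,q}_{loc}$ for $q<3$, and that the axial velocities converge pointwise. Hence $\Om$ solves \eqref{S} and satisfies \eqref{E1}--\eqref{E3}. Away from the origin, interior estimates give smoothness and locally uniform convergence. The strong maximum principle gives $\Om>0$. The maximum principle for $\Om_n$ shows that $\max_{\p B_R}\Om$ is nonincreasing in $R$.

It remains to prove \eqref{E4}. Let $|x|\ge1$. By \eqref{E3}, \eqref{sets} and the div--curl estimate, the $L^6$ norm of $u$ on the unit ball about $x$ is $O(|x|)$. After rescaling the ball of radius $d=|x|^{-2}/2$ about $x$ to unit size, the drift is therefore bounded in $L^6$. Interior estimates and \eqref{sets} give $|\nabla\Om(x)|\lesssim d^{-5/2}\lesssim|x|^5$.

Let $t=\max_{\p B_R}\Om$, and suppose that $tR$ exceeds a large constant. Every sphere $\p B_\rho$ with $R/2<\rho<R$ contains a cap of radius $cR^{-6}$ on which $\Om\ge3t/4$. By \eqref{E1}, for half of these radii the set $\{\Om\le t/2\}$ covers at least half of the sphere. Apply Lemma \ref{cap} to $\min((\Om-t/2)_+,t/4)$ on these spheres. This gives
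\[
\frac{Rt^2}{\log R}\lesssim\int_{\{\Om<t\}}|\nabla\Om|^2dx\le\pi t ,
\]
which is \eqref{E4}.
\end{proof}

\subsection{The pressure and the Bernoulli function}
Set $\theta=2\Om$ and
\[
p=(-\Delta)^{-1}\p_i\p_j(u_iu_j)-(-\Delta)^{-1}\p_z\theta,\qquad \Phi=p+\tfrac12|u|^2 .
\]
Both convolution integrals converge at infinity, by \eqref{E2} and \eqref{E3}.

\begin{proposition}\label{press}
The triple $(u,p,\theta)$ solves \eqref{B}, and $u$ is continuous. For $R\ge1$, $t>0$, and $h\in C_c^1(B_R)$ with $|h|+R|\nabla h|\le1$,
\begin{equation}\label{CZ}
\Big|\int\Phi h\,dx\Big|\lesssim R^2,\qquad |\{x\in B_R:|\Phi|>t\}|\lesssim\frac{R^2}t .
\end{equation}
Away from the origin,
\begin{equation}\label{Phi}
\Phi_r=-r(w\Om-\Om_z),\qquad \Phi_z=r(v\Om-\Om_r).
\end{equation}
On each half-axis $\{r=0,\ \pm z>0\}$, $\Phi$ equals a constant $\Phi_\pm$, and $\Phi_+-\Phi_-=\frac12$.
\end{proposition}
\begin{proof}
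Moving the operators onto $h$, we obtain
\[
\Big|\int ph\,dx\Big|\lesssim\int\frac{|u|^2\,dx}{(1+|x|/R)^3}+R\int\frac{\theta\,dx}{(1+|x|/R)^2}\lesssim R^2 .
\]
This gives the first bound in \eqref{CZ}. For the second, apply the weak $(1,1)$ Calder\'on--Zygmund estimate to $u_iu_j1_{B_{2R}}$. All other contributions to $\Phi$ have norm $O(R^2)$ in $L^1(B_R)$.

The field $u\cdot\nabla u+\nabla p-\Delta u-\theta e$ is divergence free. It is curl free by \eqref{curl}, and hence harmonic. Its averages against radial bumps of radius $R$ tend to zero as $R\to\infty$, by the bounds above. So it vanishes. Stokes regularity gives $u\in W^{2,q}_{loc}$ for $q<3$, so $u$ is continuous.

The relations \eqref{Phi} are the components of $\nabla\Phi=u\times\curl u+\Delta u+2\Om e$. They say that $\Phi$ is a Stokes stream function for $u\Om-\nabla\Om$. The flux of this field out of a sphere about the origin is thus $2\pi(\Phi_+-\Phi_-)$. By \eqref{S}, it equals $\pi$.
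\end{proof}

\subsection{Decay away from the axis}
\begin{lemma}\label{cone}
For each $\eta\in(0,1)$, we have $|u(x)|\le C_\eta|x|^{-1/8}$ when $r\ge\eta|x|$ and $|x|$ is large.
\end{lemma}
\begin{proof}
Let $R=|x|$, and let $D$ be the disc of radius $\eta R/2$ about $(r,z)$ in the meridian plane. Choose $a\in(-2R,-R)$ with $w_0(a)\lesssim R^{-1/2}$. Then \eqref{axis} gives $\int_D\Om\,dr\,dz\lesssim R^{-1/2}$.

We use the maximum principle on a well chosen circle, as in \cite{GW}. Put $t=\Om(x)$ and $f=\min(\Om,t)$. By \eqref{E1}, there is a concentric circle in $D$, of radius comparable to $R$, on which $\int f\lesssim R^{-3/2}$ and $\int|\nabla f|^2\lesssim tR^{-2}$. On this circle $\max f=t$. The one-dimensional inequality $\|f\|_\infty^3\lesssim R^{-3}\|f\|_1^3+\|f\|_1\|f'\|_2^2$ then gives $t\lesssim R^{-7/4}$.

Applying this with $\eta/3$ in place of $\eta$, we get $r\Om\lesssim R^{-3/4}$ on $D$. By the three-dimensional Biot--Savart law, the vorticity over $D$ contributes to $|u(x)|$ at most
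\[
C\int_D\frac{r'\Om(r',z')\,dr'dz'}{|(r,z)-(r',z')|}\lesssim\|r\Om\|_{L^\infty(D)}^{1/2}\|r\Om\|_{L^1(D)}^{1/2}\lesssim R^{-1/8}.
\]
The remaining vorticity contributes $O(w_0(a))$, by the kernel bound used for \eqref{far}.
\end{proof}

\section{Slenderness of the plume}\label{s4}
We now show that near the upper half-axis the flow is almost vertical and the pressure is almost zero.

\begin{theorem}\label{slender}
We have $\Phi_+=\frac12$, and $w_0(a)\to0$ as $a\to-\infty$. Let $\alpha=10^{-3}$. For each large $z$ there is a nonincreasing function $s\mapsto\tilde w(s,z)\in[0,1]$ such that
\[
|w-\tilde w|+|v|+|p|\lesssim z^{-\alpha}\qquad\text{for }0\le s\le z^{1+\alpha}.
\]
\end{theorem}

\subsection{The integral estimate}
\begin{proposition}\label{int}
We have $\Phi_-=0$ and $\Phi_+=\frac12$. For large $\la$,
\begin{equation}\label{key}
\int_{|z-\la|<\la/4}(w_0-1)^2dz+\int_{B_{\la/4}(\la)}\frac{v^2}{r^2}\,dm\lesssim\log\la .
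\end{equation}
\end{proposition}
\begin{proof}
We treat the two half-axes together. Let $\zeta$ be the square of a standard radial cutoff which is supported in $B_{\la/2}(\pm\la)$ and equals $1$ on $B_{\la/4}(\pm\la)$. Then
\[
|\nabla\zeta|\lesssim\la^{-1}\sqrt\zeta,\qquad |\zeta_s|+\la|\nabla\zeta_s|\lesssim\la^{-2}.
\]
Integrals in $dz$ alone are taken along the axis. Put $A=\int\zeta v^2r^{-2}dm$.

{\bf Step 1. An upper bound for the axial velocity.}
Incompressibility gives
\[
rw\Om=(vw)_z+\tfrac12(v^2-w^2)_r+v^2/r;
\]
compare \cite{EY}. Therefore
\[
\int\zeta w\Om\,dm=\frac12\int\zeta w_0^2\,dz+A+\int\Big(\frac{\zeta_s}2(w^2-v^2)-\zeta_z\frac{vw}r\Big)dm .
\]
By \eqref{E3}, the last integral is $O(1+\sqrt A)$. On the other hand, \eqref{Phi}, \eqref{CZ} and \eqref{E2} give
\[
\int\zeta w\Om\,dm=\Phi_\pm\int\zeta\,dz+\int(\zeta_s\Phi-\zeta_z\Om)\,dm=\Phi_\pm\int\zeta\,dz+O(1).
\]
Thus
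\begin{equation}\label{up}
\frac12\int\zeta\,(w_0^2-2\Phi_\pm)\,dz+A\lesssim1+\sqrt A .
\end{equation}
Letting $\la\to\infty$ shows that $\Phi_\pm\ge0$.

{\bf Step 2. A lower bound for the axial velocity.}
Suppose that $\gamma=\sqrt{2\Phi_\pm}>0$, and take $\la>\gamma^{-2}$. Set
\[
\tilde\Om=\Om+\la^{-3},\qquad \tilde\Phi=\Phi-\la^{-3}\psi,\qquad \ell=\log\tilde\Om,\qquad V=u-\nabla\ell .
\]
Then \eqref{Phi} holds for $(\tilde\Phi,\tilde\Om)$, and $|\ell|\lesssim\log\la$ on $\operatorname{supp}\zeta$. Define
\[
b=\min\Big\{\gamma,\ \max\big\{\la^{-1/2},\,(2\max(\tilde\Phi,0))^{1/2}\big\}\Big\},
\]
and let
\[
\mathcal S=\{\la^{-1/2}<b<\gamma\},\qquad J=1_{\mathcal S}\,\tilde\Om V/b .
\]
On $\operatorname{supp}\zeta$ the function $b$ is Lipschitz and equals $\gamma$ on the axis. Almost everywhere,
\[
b_r=-r\,J\cdot e,\qquad b_z=r\,J\cdot e_r .
\]
Since $\tilde\Phi\le\Phi$, \eqref{CZ} yields
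\begin{equation}\label{b2}
\int_{\operatorname{supp}\zeta}b^2dm\lesssim\la^2+\la^2\int_{1/\la}^{\gamma^2}\frac{dt}t\lesssim\la^2\log\la .
\end{equation}

We use three identities. The first comes from testing $v_z-w_r=r\Om$ with $\zeta b$. The second comes from integrating $\zeta\,\p_s(b^2)$. The third holds because $J$ is divergence free:
\begin{align*}
\int\zeta\,(b\Om+u\cdot J)\,dm&=\gamma\int\zeta w_0\,dz+\int b\Big(w\zeta_s-\frac vr\zeta_z\Big)dm,\\
2\int\zeta b\,J\cdot e\,dm&=\gamma^2\int\zeta\,dz+\int\zeta_sb^2dm,\\
\int\zeta J\cdot\nabla\ell\,dm&=-\int\ell\,J\cdot\nabla\zeta\,dm .
\end{align*}
Consider the nonnegative quantity
\[
D=\int_{\mathcal S}\zeta\tilde\Om\,\frac{|V-be|^2}b\,dm=\int\zeta\big(u\cdot J-J\cdot\nabla\ell-2b\,J\cdot e+1_{\mathcal S}b\tilde\Om\big)dm .
\]
The three identities, \eqref{b2} and \eqref{E3} give
\[
D\le\gamma\int\zeta(w_0-\gamma)\,dz+C\big(\log\la+\sqrt{A\log\la}\big)+\int\ell\,J\cdot\nabla\zeta\,dm .
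\]
We have $|J|\le1_{\mathcal S}\tilde\Om(1+|V-be|/b)$, $b\ge\la^{-1/2}$, and $\int_{\operatorname{supp}\zeta}\tilde\Om\,dm\lesssim\la$. Hence the last integral is at most $C\la^{-1}(\la+\la^{3/4}\sqrt D)\log\la$. Absorbing $\sqrt D$, we obtain
\begin{equation}\label{low}
-\gamma\int\zeta(w_0-\gamma)\,dz\lesssim\log\la+\sqrt{A\log\la}.
\end{equation}

{\bf Step 3. Conclusion.}
Adding \eqref{up} and \eqref{low} gives
\[
\int\zeta(w_0-\gamma)^2dz+A\lesssim\log\la .
\]
On the lower half-axis, this contradicts \eqref{E3} for large $\la$. So $\Phi_-=0$. Then $\Phi_+=\frac12$, and the estimate on the upper half-axis is \eqref{key}.
\end{proof}

\subsection{The pointwise estimates}
\begin{proof}[Proof of Theorem \ref{slender}]
For large $|a|$, put $L=|a|^{1/2+\alpha}$, $\Lambda=|a|^{3\alpha}$, and $(U,P)(y)=(u,p)(ae+Ly)$. By \eqref{E2} and \eqref{E4}, on $B_4$ we have $\|U\|_{L^2}\lesssim1$, $|\curl U|\lesssim\Lambda$, and
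\begin{equation}\label{micro}
U\cdot\nabla U+\nabla P=L^{-1}\Delta U+L\theta e,\qquad 0\le L\theta\le1 .
\end{equation}
Hence $\|U\|_{W^{1,6}(B_3)}\lesssim\Lambda$. Both $\nabla P$ and $\Delta P=\dv(L\theta e-U\cdot\nabla U)$ are $O(\Lambda^2)$ in $W^{-1,6}(B_3)$. Interior estimates and Morrey's inequality give
\[
\|U\|_{C^{1/2}(B_3)}\lesssim\Lambda,\qquad [P]_{C^{1/2}(B_2)}\lesssim\Lambda^2 .
\]

Suppose that $\|f\|_{C^{1/2}(B_3)}\lesssim\Lambda$ and $\int_{B_3}f^2\lesssim|a|^{-1/2}$. If $|f|=\mu$ at a point of $B_2$, then $|f|\ge\mu/2$ within distance $c(\mu/\Lambda)^2$ of it. So $|f|\lesssim\Lambda|a|^{-1/16}$ on $B_2$. The same conclusion holds for functions on the axis. For $a<0$, \eqref{E3} now gives $w_0(a)\to0$. For $a>0$, write $U'$ for the horizontal part of $U$. Then \eqref{key} gives
\[
\sup_{B_2}|U'|+|w_0(a)-1|\lesssim\Lambda a^{-1/16}.
\]

Mollify the horizontal part of \eqref{micro}, written in divergence form, at scale $h=a^{-1/24}$. The mollified pressure has horizontal gradient $O(\Lambda^2a^{-1/16}h^{-1})$ on $B_1$, and it differs from $P$ by $O(\Lambda^2h^{1/2})$. Both errors are $O(\Lambda^2a^{-1/48})$, hence $O(a^{-\alpha})$. On the axis $p=(1-w_0^2)/2$. Thus $|p|\lesssim a^{-\alpha}$ at height $a$ for $r\le L$.

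Similarly, mollify the inequality $w_r\le v_z$ in the vertical direction only. With $s_*=L^2/2$, this gives
\[
w(s_2,a)\le w(s_1,a)+Ca^{-\alpha}\qquad(0\le s_1\le s_2\le s_*).
\]
For $s\le a^{1+\alpha}$ we deduce
\[
0\le\psi(s_*,a)\le Cs+(s_*-s)\big(w(s,a)+Ca^{-\alpha}\big),
\]
so $w(s,a)\ge-Ca^{-\alpha}$. For these $s$, let $\tilde w(s,a)$ be the truncation of $\min_{s'\le s}w(s',a)$ to $[0,1]$. Put $\tilde w=0$ for larger $s$.
\end{proof}

\section{Convergence to the self-similar plume: Proof of Theorem \ref{main}}\label{s5}
Let $\eps=1/\la$ and
\[
(\psi^\la,\Om^\la,w^\la,\tilde w^\la,v^\la,p^\la,\Phi^\la)(s,z)=(\la^{-1}\psi,\la\Om,w,\tilde w,v,p,\Phi)(\la s,\la z).
\]
The profile \eqref{Yih} is invariant under this scaling. It reads
\begin{equation}\label{prof}
\psi_Y=\frac{6zs}{6z+s},\qquad w_Y=\Big(1-\frac{\psi_Y}{6z}\Big)^2,\qquad \Om_Y=\frac{\theta_Y}2=\frac1{3z}\Big(1-\frac{\psi_Y}{6z}\Big)^3 .
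\end{equation}

\begin{theorem}\label{conv}
As $\la\to\infty$, $(w^\la,\Om^\la)\to(w_Y,\Om_Y)$ uniformly on compact subsets of $\{s\ge0,\ z>0\}$.
\end{theorem}

Until Subsection \ref{last} we omit the superscript $\la$. The scaled functions satisfy $w=\psi_s$, $v^2=\eps\psi_z^2/(2s)$, and
\begin{gather}
\Om=-w_s-\eps\,\p_z\frac{\psi_z}{2s},\qquad (w^2+p)_z-(\psi_zw)_s=-2s\Om_s,\label{sc1}\\
\Phi_s=-w\Om+\eps\Om_z,\qquad \Phi_z=-\psi_z\Om-2s\Om_s .\label{sc2}
\end{gather}
Put $\sigma=\alpha/10$. Let $I\subset(0,\infty)$ be a compact interval, and let $\Sigma=[0,\la^\sigma]\times I$. Theorem \ref{slender}, \eqref{key}, \eqref{E1} and \eqref{E4} give
\begin{gather}
|w-\tilde w|+|v|+|p|\lesssim\la^{-\alpha},\qquad 0<\Om\lesssim\log\la\qquad\text{on }\Sigma,\label{sc3}\\
\int_\Sigma\Big(\frac{\psi_z^2}{s^2}+s\Om_s^2+\eps\Om_z^2\Big)dm\lesssim\log\la .\label{sc4}
\end{gather}
By \eqref{E3}, there is an absolute constant $C$ such that, for each $T>0$ and all large $\la$,
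\begin{equation}\label{sc5}
\int_T^{2T}\!\!\int_0^{\la^\sigma}w^2\,ds\,dz\le CT^2 .
\end{equation}

\subsection{The boundary layer limit}
We have no uniform bound on $\psi_z$. We therefore test with functions of the von Mises variables $(\psi,z)$, for which the main terms containing $\psi_z$ cancel.

Let $\zeta(s)=\zeta_0(\log s/(\sigma\log\la))$, where $\zeta_0$ is a fixed smooth cutoff equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Then $s|\zeta'|+s^2|\zeta''|\lesssim1/\log\la$.

\begin{lemma}\label{lin}
Let $G(\psi,z)$ be smooth and bounded, with bounded derivatives, on $[0,\infty)\times I$. Uniformly for $z_1,z_2\in I$,
\begin{multline}\label{mom}
\Big[\int\zeta Gw^2ds\Big]_{z_1}^{z_2}=\int_{z_1}^{z_2}2G(0,z)\,dz\\
+\int_{z_1}^{z_2}\!\!\int\zeta\,(G_z+3G_\psi+swG_{\psi\psi})\,w^2\,ds\,dz+o(1).
\end{multline}
Moreover, $\int\zeta w^2ds\to2z$ locally uniformly in $z>0$.
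\end{lemma}
\begin{proof}
Multiply the second equation in \eqref{sc1} by $\zeta G$. This gives
\begin{multline*}
\frac d{dz}\int\zeta G(w^2+p)\,ds=\int\zeta G_z(w^2+p)\,ds+\int\psi_z(pG_\psi\zeta-wG\zeta')\,ds\\
+2\int\Om G(s\zeta)'ds+2\int w\Om\,s\zeta G_\psi\,ds .
\end{multline*}
Integrate in $z$. By \eqref{sc3} and \eqref{sc4}, the terms containing $p$ are $O(\la^{2\sigma-\alpha})$. By \eqref{sc4} and \eqref{sc5},
\[
\int_\Sigma|\psi_zw\zeta'|\,dm\lesssim\frac{\|\psi_z/s\|_{L^2(\Sigma)}\|w\|_{L^2(\Sigma)}}{\log\la}\lesssim(\log\la)^{-1/2}.
\]
The first equations in \eqref{sc1} and \eqref{sc2} give
\begin{align*}
2\int\Om G(s\zeta)'ds&=2w(0,z)G(0,z)+2\int w\big(wG_\psi(s\zeta)'+G(s\zeta)''\big)ds\\
&\quad-\eps\int G(s\zeta)'\,\p_z\frac{\psi_z}s\,ds,\\
2\int w\Om\,s\zeta G_\psi\,ds&=\int2\Phi\big((s\zeta)'G_\psi+s\zeta wG_{\psi\psi}\big)ds+2\eps\int\Om_z\,s\zeta G_\psi\,ds .
\end{align*}
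The terms containing $\eps$ are $o(1)$ after integration in $z$. For the second one, use \eqref{sc4}. For the first, integrate by parts in $z$ and use $\eps\psi_z^2/s=2v^2$ and $\eps|\psi_z|/s=|v|\sqrt{2\eps/s}$.

The remaining terms with derivatives of $\zeta$ are supported in $s\ge1$ and are $O((w^2+|w|/s)/\log\la)$. Their integrals vanish in the limit, by \eqref{sc5}. Finally, $2\Phi=w^2+O(\la^{-\alpha})$ and $w(0,z)=1+O(\la^{-\alpha})$. This proves \eqref{mom}.

Taking $G=1$, we find constants $c_\la$ such that $\int\zeta w^2ds-2z-c_\la\to0$ locally uniformly. Positivity and \eqref{sc5} give $\limsup|c_\la|\lesssim T$ for every $T>0$. So $c_\la\to0$.
\end{proof}

Let $\mathcal K$ be the set of nonincreasing functions $(0,\infty)\to[0,1]$. It is a compact metric space under $L^1_{loc}$ convergence.

\begin{proposition}\label{limit}
Every sequence $\la\to\infty$ has a subsequence along which $\tilde w(\cdot,z)\to\bar w(\cdot,z)$ in $\mathcal K$, locally uniformly in $z$, for some $\bar w\in C((0,\infty);\mathcal K)$. Put $\bar\psi=\int_0^s\bar w$ and $E(z)=\int_0^\infty\bar w^{5/2}ds$. Then:

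{\rm(a)} $\int_0^\infty\bar w^2ds\le2z$;

{\rm(b)} if $G$ vanishes for large $\psi$, then $(\bar\psi,\bar w)$ satisfies \eqref{mom} with $\zeta=1$ and with no error term;

{\rm(c)} for $0<z_1<z_2$,
\[
E(z_2)-E(z_1)+\frac83\int_{z_1}^{z_2}\!\!\int_0^\infty s\,|\p_s\bar w^{3/4}|^2\,ds\,dz\le2(z_2-z_1).
\]
\end{proposition}
\begin{proof}
{\bf Step 1. Compactness.}
For $f\in\mathcal K$, put $\Psi_f=\int_0^sf$. Then
\[
sf\le\Psi_f,\qquad \int_S^\infty1_{\{\Psi_f\le K\}}f^2ds\le K^2/S .
\]
So for $G$ vanishing for large $\psi$, the $s$-integrals in \eqref{mom}, taken with $\zeta=1$, are continuous functionals on $\mathcal K$. By this tail bound and \eqref{sc3}, replacing $(\psi,w,\zeta)$ by $(\Psi_{\tilde w},\tilde w,1)$ in \eqref{mom} costs $o(1)$.

For $G\in C_c^\infty([0,\infty))$, let
\[
N_G(f)=\int G(\Psi_f)f^2ds=\int G(\psi)f\,d\psi .
\]
Countably many $N_G$ determine $f$ as a function of $\psi$. They therefore determine $f$ itself, because $ds=d\psi/f$ where $f>0$. So they embed $\mathcal K$ homeomorphically in $\R^{\mathbb N}$. By \eqref{mom}, each $N_G(\tilde w(\cdot,z))$ is uniformly Lipschitz in $z$ up to an error $o(1)$. The Arzel\`a--Ascoli argument gives the convergence and (b). Fatou's lemma and Lemma \ref{lin} give (a).

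{\bf Step 2. The entropy inequality.}
Let $\beta,F$ be smooth functions which vanish on $(-\infty,\delta]$ for some $\delta>0$ and satisfy $\beta''=(F')^2$. Put $b=(2\max(\Phi,0))^{1/2}$. Then $b(0,z)=1$ and $b^2=\tilde w^2+O(\la^{-\alpha})$ on $\Sigma$. By Lemma \ref{lin} and monotonicity, $S\tilde w(S,z)^2\le2z+o(1)$ for each fixed $S$. Choose $S$ so that $b(S,z)<\delta/2$ on $I$ for large $\la$.

On the set $\{b\ge\delta,\ s\le S,\ z\in I\}$ we have $w/b=1+O(\la^{-\alpha})$. By \eqref{sc2}--\eqref{sc4}, on this set
\begin{equation}\label{Ob}
\Om+b_s=(1-w/b)\Om+\eps\Om_z/b=O(\la^{-\alpha}\log\la)\quad\text{in }L^2 .
\end{equation}
In particular $b_s=O(\log\la)$ in $L^2$ there. From \eqref{sc2} we also have
\[
(\beta(b)w)_z-(\beta(b)\psi_z)_s=-\frac{\beta'(b)}b\,(2sw\Om_s+\eps\psi_z\Om_z).
\]
Integrate over $[0,S]\times[z_1,z_2]$, and use \eqref{sc3}, \eqref{sc4} and then \eqref{Ob}. We find
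\begin{align*}
\Big[\int_0^S\beta(b)w\,ds\Big]_{z_1}^{z_2}
&=-2\int\beta'(b)\,s\Om_s\,dm+o(1)\\
&=2\int\Om\big(\beta'(b)+s\beta''(b)b_s\big)dm+o(1)\\
&=2\beta(1)(z_2-z_1)-2\int s\,|\p_sF(b)|^2dm+o(1).
\end{align*}
Let $\la\to\infty$, using lower semicontinuity in the last integral. Then let $F'(t)$ increase to $\frac{\sqrt3}2t^{-1/4}$ on $t>0$. Thus $\beta(t)\uparrow t^{3/2}$ and $F(t)\uparrow\frac2{\sqrt3}t^{3/4}$, and (c) follows.
\end{proof}

\subsection{Identification of the limit}
\begin{proposition}\label{rigid}
In Proposition \ref{limit}, $\bar w=w_Y$.
\end{proposition}
\begin{proof}
{\bf Step 1. An upper bound for $E$.}
By (a), $E(z)\le2z$ and $\int_S^\infty\bar w^{5/2}ds\le2z(2z/S)^{1/4}$. So $E$ is continuous on $[0,\infty)$, with $E(0)=0$. Apply Lemma \ref{GN} to $\bar w^{3/4}$. Together with (a) and (c), this gives
\[
E(z_2)-E(z_1)\le\int_{z_1}^{z_2}\Big(2-\frac4{27}\Big(\frac{E(z)}z\Big)^3\Big)dz .
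\]
Wherever $E>3z/2$, the integrand is less than $3/2$. Hence
\begin{equation}\label{Eup}
E(z)\le 3z/2\qquad\text{for all }z>0 .
\end{equation}

{\bf Step 2. A matching lower bound.}
In (b), take $G=g(\psi-3z)$, where $g\ge0$ is smooth, convex, and zero for large arguments. Then $G_z+3G_\psi=0$ and $G_{\psi\psi}\ge0$. Letting $z_1\to0$, we obtain
\[
\int g(\bar\psi-3z)\,\bar w^2ds\ge2\int_0^zg(-3z')\,dz' .
\]
Fix $z$ and let $g(t)$ tend to $(3z-t)_+$. With $q=(1-\bar\psi/(6z))_+$, the result is
\[
\int q\bar w^2ds\ge\frac{3z}2 .
\]

{\bf Step 3. The case of equality.}
We have $\int q^3\bar w\,ds\le\int_0^{6z}(1-\psi/(6z))^3d\psi=3z/2$. Young's inequality and \eqref{Eup} give
\[
\frac{3z}2\le\int q\bar w^2ds\le\frac13\int q^3\bar w\,ds+\frac23E(z)\le\frac{3z}2 .
\]
So equality holds throughout. It follows that $\bar w=q^2$ almost everywhere on $\{\bar w>0\}$, and that $\bar\psi(\infty,z)\ge6z$. On the interval where $\bar w>0$, the equation $\bar\psi_s=(1-\bar\psi/(6z))_+^2$ gives $\bar\psi=\psi_Y<6z$. This interval is therefore all of $(0,\infty)$.
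\end{proof}

\subsection{Convergence of the temperature}
\begin{proof}[Proof of Theorem \ref{conv}]
The limit in Proposition \ref{limit} does not depend on the subsequence. The functions $\tilde w$ are monotone and at most $1$, while $w_Y$ is continuous with $w_Y(0,z)=1$. Hence $w\to w_Y$ and $\psi\to\psi_Y$ uniformly on compact subsets of $\{s\ge0,\ z>0\}$. It remains to treat $\Om$.

{\bf Step 1. The equation for the error.}
Write $s=|y|^2/2$ with $y\in\R^2$, and put $\nabla_\eps=(\nabla_y,\sqrt\eps\,\p_z)$. The operator $\mathcal T=w\p_z-\psi_z\p_s$ is a divergence-free transport. We have $\mathcal T\Om=\nabla_\eps\cdot\nabla_\eps\Om$. For a function $G(\psi,z)$,
\begin{equation}\label{chain}
\mathcal TG=wG_z,\qquad \nabla_\eps G=\big(G_\psi wy,\ -G_\psi v|y|+\sqrt\eps\,G_z\big).
\end{equation}
Take $G=(3z)^{-1}(1-\psi/(6z))^3$ and $d=\Om-G(\psi,z)$. A computation from \eqref{prof} gives $w_YG_z(\psi_Y,z)=\Delta_y\Om_Y$. Therefore
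\[
\mathcal Td-\nabla_\eps\cdot\nabla_\eps d=F_0+\nabla_\eps\cdot F_1,
\]
where $F_0=\Delta_y\Om_Y-wG_z$ and $F_1=\nabla_\eps G-(\nabla_y\Om_Y,0)$. Both tend to zero locally uniformly.

{\bf Step 2. A local bound, uniform in $\eps$.}
Let $\mathcal Q'$ and $\mathcal Q$ be two sets of the form $\{\psi/z<k,\ z_1<z<z_2,\ s\le S\}$, with $k<6$. The parameters $k,z_1,z_2$ of $\mathcal Q'$ lie strictly inside those of $\mathcal Q$. We choose $S$ so large that neither set reaches $s=S$ for large $\la$. Every compact set lies in some such $\mathcal Q'$. On $\mathcal Q$ we have $w\ge2c$ for a constant $c>0$. Put $\mu_\la=\sup_{\mathcal Q}(|F_0|+|F_1|)$.

Let $\eta(\psi,z)$ be a cutoff supported in $\mathcal Q$. By \eqref{chain}, $|\mathcal T\eta|+|\nabla_\eps\eta|\lesssim\|\eta\|_{C^1}$. For $t\ge0$ put $f=(\pm d-t)_+$, and test the equation for $\pm d$ with $\eta^2hf$. We take first $h=1$, and then $h(z)=\exp(-c(z-z_*)_+/\eps)$ with $z_*$ arbitrary.

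In the second case, the transport term contributes at least $c^2\eps^{-1}\int_{z>z_*}\eta^2hf^2$ through $h'$. The diffusion term containing $h'$ is bounded by
\[
c\int_{z>z_*}\eta^2hf|f_z|\le\frac\eps2\int\eta^2hf_z^2+\frac{c^2}{2\eps}\int_{z>z_*}\eta^2hf^2 .
\]
The other terms are handled by Young's inequality. We obtain
\[
\frac1\eps\int_{z_*}^{z_*+\eps}\!\!\int(\eta f)^2dy\,dz+\iint|\nabla_\eps(\eta f)|^2\lesssim\|\eta\|_{C^1}^2\iint_{\operatorname{supp}\eta}\big(f^2+\mu_\la^21_{\{f>0\}}\big).
\]
The left side controls $\int(\eta f)^2dy$ at $z=z_*$, by the one-dimensional trace inequality. We thus have the usual parabolic energy inequalities for $f$, with constants independent of $\eps$. De Giorgi's iteration \cite[Ch.~II]{LSU}, followed by the standard interpolation from $L^2$ to $L^1$, gives
\begin{equation}\label{DG}
\sup_{\mathcal Q'}|d|+\|\nabla_yd\|_{L^2(\mathcal Q')}\lesssim\|d\|_{L^1(\mathcal Q)}+\mu_\la .
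\end{equation}

{\bf Step 3. Conclusion.}
Since $w_Y>0$, \eqref{Ob} now holds on every compact set. So $\Om$ is locally bounded in $L^1$, and $H=\int_0^s(\Om-\Om_Y)\,ds'$ tends to zero in $L^2_{loc}$. By \eqref{DG}, $\Om$ is bounded in $L^\infty_{loc}$ and $\nabla_y\Om$ is bounded in $L^2_{loc}$. For any cutoff $\chi$ supported in $\{s>0,\ z>0\}$,
\[
\int\chi(\Om-\Om_Y)^2dm=-\int H\,\p_s\big(\chi(\Om-\Om_Y)\big)dm\to0 .
\]
With the uniform bound, this shows that $d\to0$ in $L^1(\mathcal Q)$. A second application of \eqref{DG} finishes the proof.
\end{proof}

\subsection{Completion of the proof}\label{last}
\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
We return to the unscaled functions. Existence and the bounds in (i), and hence \eqref{rest}, follow from Theorem \ref{exist} and Proposition \ref{press}. Decay along rays follows from Lemma \ref{cone} and Theorem \ref{slender}. Part (ii) is Theorem \ref{conv} at scaled height $1$, together with the bound on $v$ in Theorem \ref{slender}.

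For (iii), put $k_R=\frac12(g_{-2R}-g_{2R})\ge0$. The bounded function $w_0$ tends to $1$ at $+\infty$ and to $0$ at $-\infty$. So \eqref{axis} gives
\[
R^{-1}\int k_R\,\Om\,dm=R^{-1}\int_{-2R}^{2R}w_0\to2 .
\]
Fix $\tau>0$. Since $\int_0^\infty\Om_Y\,ds=1$ for $z>0$, there is a compact set $\mathcal C\subset\{s\ge0,\ 0<z<2\}$ with $\int_{\mathcal C}\Om_Y\,dm>2-\tau$. Let $\mathcal C_R$ be its dilation by $R$ in the variables $(s,z)$. On $\mathcal C_R$ we have $k_R\to1$ uniformly, and $R^{-1}\int_{\mathcal C_R}|\Om-\Om_Y|\,dm\to0$ by Theorem \ref{conv}. Since $k_R\ge\frac13$ on $B_R$,
\[
\limsup_{R\to\infty}R^{-1}\int_{B_R\setminus\mathcal C_R}(\Om+\Om_Y)\,dm\le4\tau .
\]
This proves (iii). The corollary follows from (ii) and the identity $|\curl u|=r\theta/2$.
\end{proof}

\appendix
\section{Two functional inequalities}
\begin{lemma}\label{cap}
Suppose that $f\in H^1(\mathbb S^2)$ vanishes on a set of at least half the area, and that $f\ge1$ on a cap of radius $d<1/2$. Then $\int|\nabla f|^2\gtrsim1/\log(1/d)$.
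\end{lemma}
\begin{proof}
The Poincar\'e and Sobolev inequalities give $d^{2/q}\lesssim\|f\|_{L^q}\lesssim\sqrt q\,\|\nabla f\|_{L^2}$ for $q\ge2$. Take $q=2+\log(1/d)$.
\end{proof}

\begin{lemma}\label{GN}
Let $f\in L^{8/3}(0,\infty)$ be bounded, nonnegative and locally absolutely continuous. Then
\[
\Big(\int_0^\infty f^{10/3}ds\Big)^3\le\frac94\Big(\int_0^\infty s|f'|^2ds\Big)\Big(\int_0^\infty f^{8/3}ds\Big)^3 .
\]
\end{lemma}
\begin{proof}
We use \cite[Theorem 1]{DD} in dimension two with exponent $5/3$. It states that, for $f\in L^{8/3}\cap L^{10/3}(\R^2)$ with $\nabla f\in L^2$, the best constant in
\[
\|f\|_{L^{10/3}}\le A\|\nabla f\|_{L^2}^{1/5}\|f\|_{L^{8/3}}^{4/5}
\]
is attained by $(1+|y|^2)^{-3/2}$ and its dilations. Apply this to radial functions, with $s=|y|^2/2$. For $f=(1+s)^{-3/2}$, the three integrals in the lemma equal $\frac14$, $\frac3{16}$ and $\frac13$. This gives the constant $\frac94$.
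\end{proof}

\end{document}
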